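\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}
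\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bd}{\mathbf d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Loj}{{\L}ojasiewicz}

\title[Quantitative stability in every homotopy class]{Quantitative stability of the Dirichlet energy in every homotopy class of maps from a surface to an analytic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet energy in an arbitrary homotopy class of maps from a closed surface to a closed real analytic manifold. The infimum need not be attained, and the natural minimisers are collections consisting of a harmonic base map and finitely many harmonic spheres. We prove that the distance of a map to such a minimising collection is bounded by a power of its energy defect, and that the same power bounds the size of the regions in which the spheres are attached. There is no assumption on the genus, on the number or arrangement of bubbles, or on the Jacobi fields. The result fails for smooth targets.

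We derive it from a quantitative form of the bubble tree compactness theorem, valid at all energy levels: a map with bounded energy lies within a power of the $L^2$ norm of its tension of a collection of exactly harmonic maps.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(\Si,g)$ be a closed connected surface and let $N$ be a closed real analytic Riemannian manifold, embedded isometrically and analytically in a Euclidean space \cite{Nash}. For a homotopy class $\cC$ of continuous maps $\Si\to N$ and $v\in\cC\cap H^1$ we set
\[
E(v)=\tfrac12\int_\Si|\na v|^2,\qquad \cE(\cC)=\inf_{\cC\cap H^1}E,\qquad \de_v=E(v)-\cE(\cC).
\]
The infimum need not be attained. By the work of Sacks and Uhlenbeck \cite{SU} and its refinements \cite{DK,CT}, a minimising sequence splits into a harmonic map from $\Si$ and finitely many concentrating harmonic spheres. The problem of quantitative stability is to bound the distance of $v$ to an object of this kind in terms of the defect $\de_v$.

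We first fix the comparison objects and the notion of distance, for which we adapt \cite{Rrig,RW}. A \emph{configuration} is a finite collection of harmonic maps $\om_i:\Si_i\to N$, $0\le i\le J$, with $\Si_0=\Si$ and $\Si_i=\hat\C$ for $i\ge1$. It is a \emph{generalised minimiser} of $\cC$ if $\sum_iE(\om_i)=\cE(\cC)$ and if $\cC$ contains a map obtained by attaching the spheres $\om_1,\dots,\om_J$ to $\om_0$ along paths in $N$. Each $\om_i$ then minimises the energy in its own homotopy class.

\begin{defn}\label{def:close}
A map $v$ is \emph{$\theta$-close} to a configuration if there is a partition of $\Si$ into measurable sets $\Om_0,\dots,\Om_J$ with the following properties. Each $\Om_i$, $i\geq1$, lies in a conformal coordinate disc of diameter at most $\theta$, and is regarded as a subset of $\hat\C$ through the coordinate. For every $i\ge0$,
\begin{align}
\|\na(v-\om_i)\|_{L^2(\Om_i)}+\big\||\na\om_i|\,(v-\om_i)\big\|_{L^2(\Om_i)}&\le\theta,\label{close1}\\
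\|\na\om_i\|_{L^2(\Si_i\setminus\Om_i)}&\le\theta,\label{close2}
\end{align}
and $\|v-\om_0\|_{L^2(\Si)}\le\theta$.
\end{defn}

So $\theta$ controls the $H^1$ error on each piece, the position of each piece in the target, the interaction between the pieces and the scale at which bubbles are attached. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\Si$, $N$ and $\cC$ as above there are $\alpha>0$ and $C<\infty$ such that every $v\in\cC\cap H^1$ with $\de_v\le1$ is $C\de_v^\alpha$-close to a generalised minimiser of $\cC$.
\end{thm}

The main step of the proof is a result for almost critical points of any energy. We write $\tau(u)$ for the tension field.

\begin{thm}\label{thm:crit}
For every $\Si$, $N$ and $\Lambda<\infty$ there are $\alpha,\eps_0>0$ and $C<\infty$ such that the following holds. Every $u\in H^2(\Si,N)$ with $E(u)\le\Lambda$ and $\eps:=\|\tau(u)\|_{L^2(\Si)}\le\eps_0$ is $C\eps^\alpha$-close to a configuration with $J\le C$. Moreover $|u-\om_i|\le C\eps^\alpha$ on $\Om_i$ for every $i$.
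\end{thm}

The maps $\om_i$ do not range over a compact set. A bubble is split off only if its relative scale is below a power of $\de_v$ or $\eps$. All other bubbles are absorbed, so part of the task is to \emph{construct} exact harmonic maps which are themselves highly concentrated, with no information on the obstructions to gluing. This can be seen in the following two consequences.

\begin{cor}\label{cor}
There are constants $\alpha,\beta,c>0$, depending on $\Si$, $N$ and on $\cC$ or $\Lambda$ respectively, such that the following holds for all $K\ge2$.
\begin{enumerate}
\item[(i)] If $\cE(\cC)$ is not attained, then $\de_v\ge cK^{-\beta}$ for every $K$-Lipschitz map $v\in\cC$.
\item[(ii)] If $u\in H^2(\Si,N)$ is $K$-Lipschitz, $E(u)\le\Lambda$ and $\|\tau(u)\|_{L^2}\le K^{-\beta}$, then there is a harmonic map $\om:\Si\to N$ with $\|u-\om\|_{H^1}+\|u-\om\|_{L^\infty}\le\|\tau(u)\|_{L^2}^\alpha$.
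\end{enumerate}
\end{cor}

\begin{rmk}
Analyticity cannot be dropped, and there is no universal exponent. Let $N=S^2\times S^1$ carry the metric $(1+\phi(t))g_{S^2}+dt^2$, where $\phi\ge0$ vanishes only at $t=0$. Let $\Si=S^2$ and $v_t(x)=(x,t)$, so that $\de_{v_t}=4\pi\phi(t)$. A generalised minimiser of this class has exactly one non-constant member, which takes values in $S^2\times\{0\}$. Hence $v_t$ can only be $\theta$-close to it if $\theta\ge c|t|$. The choice $\phi=\sin^{2j}(t/2)$ forces $\alpha\le 1/(2j)$, and a smooth $\phi$ which is flat at $0$ excludes every power.
\end{rmk}

\begin{rmk}
Let $N$ be almost K\"ahler with analytic metric and let $\Si$ be oriented. Then $E(v)$ exceeds the symplectic area of $\cC$ by a fixed multiple of $\|\bar\partial v\|_{L^2}^2$. Theorem \ref{thm:main} thus shows that maps in $\cC$ with small $\|\bar\partial v\|_{L^2}$ lie within a power of this norm of a pseudoholomorphic configuration, without any transversality hypothesis.
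\end{rmk}

For degree one maps $S^2\to S^2$, stability with exponent $\frac12$ was proved by Bernand-Mantel, Muratov and Simon \cite{BMS}, see also \cite{HZ,Top}. Rupflin \cite{Rrig} treated maps $S^2\to S^2$ of any degree and showed that collections of maps, and a logarithmic loss, are then unavoidable. Rupflin and Woodward \cite{RW} obtained sharp estimates for degree one maps from surfaces of positive genus to $S^2$, where all minimisers are infinitely concentrated. Their paper is the starting point of the present one. These results are sharper than Theorem \ref{thm:main} in their settings, as our exponent is not explicit. Their proofs rely on the explicit description of harmonic spheres in $S^2$.

For general analytic targets, Simon's theory \cite{Simon} applies near a fixed harmonic map. In the presence of bubbling, \Loj\ estimates have been established for a single bubble on a constant base by Rupflin \cite{Rloj}, using the method of \cite{MRS}, and by Rupflin, Waldron and Woodward \cite{RWW}. A single bubble on a harmonic sphere is treated in \cite{Rlow} under non-degeneracy or transversality assumptions. For maps $S^2\to S^2$ there are gradient inequalities of Topping \cite{Top2} and Waldron \cite{Wal} which allow many bubbles. Theorem \ref{thm:crit} is the distance form of the \Loj\ inequality for arbitrary bubble trees. We make no claim about a gradient inequality.

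\textit{Overview of the proof.}
We describe maps near a bubble tree by their restrictions to finitely many compact pieces and by the lengths $8L_j$ of the necks between them. Lyapunov--Schmidt reduction turns the harmonic map equation into a finite system $F(\xi,L)=0$. The function $F$ has expansions in $e^{-L_j}$ and $L_je^{-L_j}$; low order terms of such expansions appear in work of Yin \cite{Yin}. We do not expect the expansions to converge, so the classical \Loj\ inequality is not available. Instead we show that they satisfy Gevrey estimates for complex $L_j$, and prove a \Loj\ inequality for all functions with this property.

The proof of this inequality removes the longest neck and argues by induction. The inductive hypothesis solves the equations up to errors which are exponentially small in the length of this neck. These errors are then handled by Weierstrass division, and a Phragm\'en--Lindel\"of argument shows that formal identities are true identities. The use of Phragm\'en--Lindel\"of for such expansions is due to Ilyashenko \cite{Il}, see \cite{KRS,GKS,Mou} for later developments. The use of Weierstrass division follows Denef and van den Dries \cite{DD}. Counting components through critical points, and arguing at non-archimedean points, are ideas of Khovanskii \cite{Kh} and Wilkie \cite{Wil}. We do not use any theorem from these works.

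\textit{Outline of the paper.}
Sections \ref{sec:adm} and \ref{sec:neck} introduce the class of functions and state the two key results, Theorem \ref{thm:loj} and Proposition \ref{prop:neck}. From these we deduce Theorem \ref{thm:crit} in Section \ref{sec:crit} and Theorem \ref{thm:main} in Section \ref{sec:main}. The key results are proved in Sections \ref{sec:loj} and \ref{sec:series}.

\textit{Notation and conventions.}
The constants $c,C>0$ may change from line to line. We pass to subsequences without relabelling, and often suppress the index $n$ of a sequence. We write $\pi_N$ for the nearest point projection to $N$.

\section{Definition and basic properties of admissible functions}\label{sec:adm}

Let $\xi$ be a variable in the complexification of a real Banach space, and let $L=(L_1,\dots,L_k)$, $k\ge0$. For small $\rho>0$ put
\[
S_\rho=\{T\in\C:\ \re T>1/\rho,\ |\im T|<\rho\re T\},\qquad X^\C_\rho=\{\|\xi\|<\rho\}\times S_\rho^k,
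\]
and let $X_\rho$ be the set of real points of $X^\C_\rho$.

\begin{defn}\label{def:adm}
A holomorphic map $f$ from $X_\rho^\C$ to a Banach space is \emph{admissible} if there is $C$ with the following property. For every $M\in\N^k$ with all $M_j\ge1$ there is a holomorphic map $f^M(\xi,L,\mu)$, bounded by $C$ on
\[
D^M_\rho=\big\{(\xi,L)\in X^\C_\rho,\quad e^{\rho\re L_j}>M_j,\quad |\mu_j|<e^{-(1-\rho)\re L_j}\text{ for all }j\big\},
\]
such that
\begin{enumerate}
\item[(i)] $f(\xi,L)=f^M(\xi,L,e^{-L_1},\dots,e^{-L_k})$ wherever the right hand side is defined;
\item[(ii)] for $a<M_j$, the coefficient of $\mu_j^a$ in $f^M$ is a polynomial in $L_j$ of degree at most $a$.
\end{enumerate}
We identify maps which agree after decreasing $\rho$. We denote by $\cA=\cA_{m,k}$ the ring of admissible scalar functions of $\xi\in\C^m$ and $L$ which are real at real points.
\end{defn}

Examples are analytic functions of $\xi$, $e^{-L_j}$ and $L_je^{-L_j}$. By (ii), $f_\infty(\xi):=f^M(\xi,L,0)$ is independent of $L$. It is the limit of $f$ as all $L_j\to\infty$.

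\begin{lemma}\label{lem:adm}
\begin{enumerate}
\item[(a)] Admissibility is preserved by sums, products, derivatives and composition with holomorphic maps. If $\xi=(\xi',\xi'')$, $f_\infty(0)=0$ and $\partial_{\xi''}f_\infty(0)$ is invertible, then the local solution $\xi''(\xi',L)$ of $f=0$ is admissible.
\item[(b)] Admissibility is preserved if we recentre $\xi$, or if we restrict some $L_j$ to a neighbourhood of a finite real value and regard it as a component of $\xi$.
\item[(c)] Let $I\subset\{1,\dots,k\}$, $a\in\N_0^I$ and $M_j>a_j/\rho$ for $j\in I$. Take the coefficient of $\prod_{j\in I}\mu_j^{a_j}$ in $f^M$ and put $\mu_j=e^{-L_j}$ for $j\notin I$. The result $f_a$ is independent of $M$. It is a polynomial in $(L_j)_{j\in I}$ whose coefficients are admissible in the other variables, with the same $\rho$. Moreover $\|f-f_0\|\le C\sum_{j\in I}e^{-\rho\re L_j}$.
\end{enumerate}
\end{lemma}

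\begin{proof}
Condition (ii) says that, modulo $\mu_j^{M_j}$, the map $f^M$ is a polynomial in $\mu_j$ and $\mu_jL_j$ with coefficients independent of $L_j$. This property is preserved by products, by substitution, by solving implicit equations and by the operators $\partial_\xi$ and $\partial_{L_j}-\mu_j\partial_{\mu_j}$. Cauchy's estimates bound derivatives on $D^M_{\rho/2}$. The Schwarz lemma shows that $f^M-f_\infty\to0$ on $D^M_{\rho'}$ as $\rho'\to0$, uniformly in $M$. So the implicit function theorem applies to all $f^M$ with the same constants. This proves (a). For (b), take $M_j=1$ and $\mu_j=e^{-L_j}$ for the variable in question.

In (c), the Taylor remainder of order $M_j$ in $\mu_j$ is $O(e^{-\rho M_j\re L_j})$ at $\mu_j=e^{-L_j}$. So the $f_a$ are coefficients of the asymptotic expansion of $f$, taken in one $L_j$ after another, and are determined by $f$. Their coefficients are admissible since they can be recovered by interpolation at finitely many values of $(L_j)_{j\in I}$. The last estimate is again the Schwarz lemma.
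\end{proof}

The following \Loj\ inequality is proved in Section \ref{sec:loj}.

\begin{thm}\label{thm:loj}
Let $F\in\cA^q$ and $\eta>0$. Let $x_n=(\xi_n,L_n)$ be real points and let $0<\eps_n\to0$ be such that
\[
\xi_n\to0,\qquad L_{j,n}\to\infty,\qquad L_{j,n}=o(|\log\eps_n|),\qquad |F(x_n)|\le\eps_n .
\]
Then, along a subsequence, there are $\alpha>0$ and real points $x_n^*$ with $F(x_n^*)=0$ and $|x_n^*-x_n|\le\eps_n^\alpha$. All the $x_n^*$ lie on one connected analytic submanifold of $X_\eta$ on which $F$ vanishes.
\end{thm}

\section{Harmonic maps on long cylinders}\label{sec:neck}

Fix analytic coordinates on $N$ centred at a point. The Christoffel symbols $\Gamma$ extend holomorphically to a neighbourhood of $0$ in $V=\C^{\dim N}$. For $V$-valued maps on the cylinder $[0,8L]\times S^1$, $L\ge1$, we write
\[
\cT(v)=\Delta v+\Gamma(v)(\partial_sv,\partial_sv)+\Gamma(v)(\partial_\vartheta v,\partial_\vartheta v).
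\]
The two ends carry the conformal coordinates $z=e^{-s+i\vartheta}$ and $w=e^{-8L}/z$. Let $d(s)=\min(s,8L-s)$, let $Q_s$ be the part of the cylinder within distance $1$ of $\{s\}\times S^1$, and let $\bar v(s)$ be the mean of $v(s,\cdot)$. We use the norm and the data
\[
\|v\|_*=\|v\|_{L^\infty}+\sup_se^{d(s)/4}\|\na v\|_{L^4(Q_s)},\qquad
\bd(v)=\big(v(0,\cdot),\ v(8L,\cdot)-\bar v(8L),\ e^L\bar v'(4L)\big).
\]
Thus one mean value in the Dirichlet data is replaced by the rescaled slope in the middle of the neck.

\begin{lemma}\label{lem:stab}
There are $\eta_0>0$ and $C$, independent of $L$, such that $\|v_1\|_*,\|v_2\|_*\le\eta_0$ implies
\[
\|v_1-v_2\|_*\le C\|\bd(v_1-v_2)\|_{H^{3/2}\times H^{3/2}\times V}+C\sup_se^{d(s)/2}\|\cT(v_1)-\cT(v_2)\|_{L^2(Q_s)}.
\]
\end{lemma}

\begin{proof}
Put $v=v_1-v_2$ and $A=\sup_se^{d(s)/2}\|\Delta v\|_{L^2(Q_s)}$. Integrating $\bar v''$ from the middle of the cylinder gives $|\bar v'(s)|\le e^{-L}\|\bd(v)\|+CAe^{-d(s)/2}$. Note that $e^{-L}\le e^{-d(s)/4}$. On the non-zero Fourier modes, the Green's function of the Dirichlet problem decays at least like $e^{-|s-s'|}$. Together with local elliptic estimates this gives
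\[
\|v-\bar v\|_{H^2(Q_s)}\le Ce^{-d(s)/2}(\|\bd(v)\|+A).
\]
Hence $\|v\|_*\le C(\|\bd(v)\|+A)$. The nonlinear terms contribute at most $C\eta_0\|v\|_*$ to $A$, and are absorbed.
\end{proof}

Let $W^1$ be the space of functions $\sum c_le^{il\vartheta}$, $c_l\in V$, with $\sum(1+|l|)|c_l|<\infty$, and let $W^1_0$ be the subspace with $c_0=0$. The embedding $C^2(S^1)\subset W^1$ is compact. The next result is proved in Section \ref{sec:series}.

\begin{prop}\label{prop:neck}
There is $\eta_1>0$ such that for all $\bd\in W^1\times W^1_0\times V$ with $\|\bd\|<\eta_1$ and all $L>1/\eta_1$ there is a $C^1$ solution $U=U(\bd,L)$ of $\cT(U)=0$ with $\bd(U)=\bd$ and $\|U\|_*\le C\|\bd\|$. It is real if $\bd$ is real, and has the following properties.
\begin{enumerate}
\item[(i)] The map $B(\bd,L)=\big(U|_{|z|=1/2},\,U|_{|w|=1/2},\,\bar U(8L)\big)\in C^2(S^1)\times C^2(S^1)\times V$ extends to an admissible map on $X^\C_{\eta_1}$.
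\item[(ii)] There are $C^1$ solutions $U^+(z)$ and $U^-(w)$ on the closed unit disc, depending holomorphically on $\bd$ and independent of $L$, such that in cylindrical coordinates
\[
\|U-U^+\|_{C^1(\{s\le4L\})}+\|U-U^-\|_{C^1(\{s\ge4L\})}\le Ce^{-L/2}.
\]
\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{thm:crit}}\label{sec:crit}

Theorem \ref{thm:crit} and Corollary \ref{cor}(ii) follow by contradiction from the next proposition, as both are trivial when $\tau(u)=0$.

\begin{prop}\label{prop:seq}
Let $u_n\in H^2(\Si,N)$ have bounded energy and $\|\tau(u_n)\|_{L^2}\le\eps_n$, where $0<\eps_n\to0$. Along a subsequence there are $\alpha>0$ and $J$ such that $u_n$ is $\eps_n^\alpha$-close to a configuration $(\om_{0,n},\dots,\om_{J,n})$, with $|u_n-\om_{i,n}|\le\eps_n^\alpha$ on $\Om_{i,n}$.

If in addition $\|\na u_n\|_{L^\infty}\le\eps_n^{-o(1)}$, then we can arrange that $J=0$, that $\|\na\om_{0,n}\|_{L^\infty}\le\eps_n^{-o(1)}$, and that $E(\om_{0,n})$ is independent of $n$.
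\end{prop}

\begin{proof}
\textit{Step 1: the bubble tree.}
The compactness theory of \cite{DT,Par,QT,LW} provides, along a subsequence, a finite rooted tree. The root corresponds to $\Si$, and every other vertex $j$ to a copy of $\hat\C$ with coordinate $\zeta_j$. This coordinate is related to a conformal coordinate $\zeta$ on the parent of $j$ by
\[
\zeta=a_{j,n}+\lambda_{j,n}\zeta_j,\qquad a_{j,n}\to a_{j,\infty},\qquad\lambda_{j,n}\to0 .
\]
If the parent is not the root, $\zeta$ is its own coordinate. Vertices with the same parent have different points $a_{j,\infty}$. On each vertex, $u_n$ converges in $H^2_{\rm loc}$ to a harmonic map $u_\infty$ away from the points $\zeta=a_{j,\infty}$ and $\zeta_j=\infty$. The limit is non-constant on the leaves other than the root. Finally, the energy of $u_n$ on $\{\lambda_{j,n}/r\le|\zeta-a_{j,n}|\le r\}$ tends to zero as first $n\to\infty$ and then $r\to0$.

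For small $r$ we put, on the $j$-th neck,
\[
z=(\zeta-a_{j,n})/r,\qquad w=1/(r\zeta_j),\qquad e^{-8L_{j,n}}=zw=\lambda_{j,n}/r^2 .
\]
In cylindrical coordinates the tension has $L^2(Q_s)$ norm at most $C\eps_ne^{-s}$. Below, $o(1)$ refers to $n\to\infty$ followed by $r\to0$. The angular energy estimate \cite[Lemma 2.1]{HRT} bounds $\int_{\{s\}\times S^1}|\partial_\vartheta u_n|^2$ by
\[
CE(u_n,\text{neck})\,e^{-d(s)}+C\int e^{-|s-s'|}|\tau(u_n)|^2\,ds'd\vartheta\le o(1)e^{-d(s)},
\]
where the neck is slightly enlarged. Each circle of the neck bounds a disc in $\Si$ of radius at most $Ce^{-s}$. Pohozaev's identity on this disc gives
\[
\Big|\int_{\{s\}\times S^1}|\partial_su_n|^2-|\partial_\vartheta u_n|^2\Big|\le C\eps_ne^{-s}.
\]
With the small energy $H^2$ estimate \cite[Lemma 2.1]{DT} we obtain
\begin{equation}\label{decay}
\|\na u_n\|_{H^1(Q_s)}\le o(1)\,e^{-d(s)/2}.
\end{equation}
In particular the two limit maps at the $j$-th neck take the same value at the node. We use coordinates on $N$ centred at this value, and now fix $r$ so small that the limit maps on the discs $\{|z|\le2\}$ and $\{|w|\le2\}$, and $\|u_n\|_*$ for large $n$, are small compared with $\eta_0$ and $\eta_1$. By \eqref{decay},
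\[
q_{j,n}:=e^{L_{j,n}}\bar u_n'(4L_{j,n})\to0 .
\]

\textit{Step 2: the matching equations.}
Let $\Theta$ be the disjoint union of the surfaces at the vertices, with the discs $\{|z|<\frac12\}$ and $\{|w|<\frac12\}$ removed. To make $\Theta$ independent of the points $a_j$, we pull back by the diffeomorphisms $\zeta\mapsto\zeta+\chi_j(\zeta)(a_j-a_{j,\infty})$. Here $\chi_j$ is a cut-off function equal to $1$ near $\{|z|\le2\}$, and we use a conformal metric which is Euclidean on its support. The resulting tension $\tau_a$ depends analytically on $a$. Maps near $u_\infty$ are written as $u=\pi_N(u_\infty+v)$ with $v\in H^2(\Theta,u_\infty^*TN)$. The unknowns are
\[
\xi=(v,\ a-a_\infty,\ q)\quad\text{and}\quad L=(L_j).
\]
The maps $u_n$ determine values $(\xi_n,L_n)$ with $\xi_n\to0$.

On each of the annuli $\{\frac12\le|z|\le2\}$ and $\{\frac12\le|w|\le2\}$, let $\cH u$ be the small harmonic map with the same boundary values as $u$. By the implicit function theorem it depends holomorphically on $v$, and $\|\cH u-u\|_{H^2}\le C\|\tau(u)\|_{L^2}$ on these annuli. By interior regularity, its trace on the unit circle is a holomorphic function of $v$ with values in $C^2(S^1)$. Let $m_j(\xi)$ be the mean of $\cH u$ over $\{|w|=1\}$ in the $j$-th neck, and set
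\[
\bd_j(\xi)=\big(\cH u|_{|z|=1},\ \cH u|_{|w|=1}-m_j(\xi),\ q_j\big).
\]
With $P$ the projection onto $u_\infty^*TN$, define
\[
\cF(\xi,L)=\Big(P\tau_a(u),\ \big[(u|_{|z|=1/2},\,u|_{|w|=1/2},\,m_j(\xi))-B(\bd_j(\xi),L_j)\big]_j\Big).
\]
This map takes values in $L^2\times\prod_j(H^{3/2}\times H^{3/2}\times V)$, and it is admissible by Proposition \ref{prop:neck} and Lemma \ref{lem:adm}. Since $C^2\subset W^1$ is compact, $d\cF_\infty(0)$ differs from the Jacobi operator with Dirichlet conditions by a compact operator and by finitely many variables and equations. It is therefore Fredholm.

Lemma \ref{lem:stab} gives
\begin{equation}\label{neckclose}
\|u_n-U(\bd_j(\xi_n),L_{j,n})\|_*\le C\eps_n .
\end{equation}
Interior $H^2$ estimates for this difference then yield $\|\cF(\xi_n,L_n)\|\le C\eps_n$. In particular $\cF_\infty(0)=0$.

\textit{Step 3: an exact solution.}
Along a subsequence, each neck is either \emph{long}, meaning $L_{j,n}\ge c|\log\eps_n|$, or \emph{short}, meaning $L_{j,n}=o(|\log\eps_n|)$. Let $\cF'$ be the limit of $\cF$ as the lengths of the long necks tend to infinity. From now on $L$ lists only the short necks. By Lemma \ref{lem:adm}(c), $\cF'$ is admissible and $\|\cF'(\xi_n,L_n)\|\le\eps_n^c$.

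Write $\xi=(\xi',\xi'')$ with $\xi'$ in the kernel of $d\cF_\infty(0)$ and $\xi''$ in a complement, and let $\Pi$ be a projection onto the range. The equation $\Pi\cF'=0$ has an admissible solution $\xi''=\phi(\xi',L)$, and $\|\xi''_n-\phi(\xi_n',L_n)\|\le C\eps_n^c$. Theorem \ref{thm:loj} applies to
\[
F(\xi',L)=(1-\Pi)\cF'(\xi',\phi(\xi',L),L).
\]
We obtain real solutions $(\xi_n^*,L_n^*)$ of $\cF'=0$ within distance $\eps_n^c$ of $(\xi_n,L_n)$, for a smaller $c>0$.

\textit{Step 4: the configuration.}
Let $(\xi,L)$ be a real solution of $\cF'=0$. Then $u$ is harmonic on $\Theta$, so $\cH u=u$. Fill each short neck with $U(\bd_j(\xi),L_j)$, and cap off the two ends of each long neck with the discs $U^\pm(\bd_j(\xi))$. On each annulus $\{\frac12\le|z|\le1\}$ or $\{\frac12\le|w|\le1\}$, the inserted map and $u$ are small harmonic maps with the same boundary values, so they coincide. Deleting the long edges splits the tree into subtrees, and we obtain one harmonic map for each of them. It is defined on $\Si$ for the subtree containing the root. For any other subtree it is defined on $\hat\C$, with the coordinate of the top vertex.

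Let $\om_{i,n}$ be the maps obtained from $(\xi_n^*,L_n^*)$. Let $\Om_{i,n}$ be the corresponding regions of $\Si$ that result from cutting along the middle circles of the original long necks. All relative scales within a subtree are at least $\eps_n^{o(1)}$. Hence, by small energy regularity, each derivative of $\om_{i,n}$ is bounded by $\eps_n^{-o(1)}$ on $\Si_i$. The coordinates defined by the old and by the new parameters differ by $\eps_n^{c-o(1)}$. Passing from one set to the other thus changes $\om_{i,n}$ by at most $\eps_n^{c-o(1)}$ in $C^2$, both on $\Theta$ and on the short necks.

It follows that $u_n-\om_{i,n}$ is bounded by a power of $\eps_n$ in $H^2(\Theta)$. The same then holds in $\|\cdot\|_*$ on the short necks. Indeed Lemma \ref{lem:stab} applies, because the factor $e^{L_j}$ in the data is $\eps_n^{-o(1)}$. On each half of a long neck we use \eqref{neckclose}, Proposition \ref{prop:neck}(ii) and $L_je^{-L_j/2}\le\eps_n^c$. Altogether,
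\[
\|u_n-\om_{i,n}\|_{L^\infty(\Om_{i,n})}+\|\na(u_n-\om_{i,n})\|_{L^2(\Om_{i,n})}\le\eps_n^\alpha
\]
for some $\alpha>0$. The set $\Si_i\setminus\Om_{i,n}$ consists of finitely many discs of radius at most $\eps_n^c$, which gives \eqref{close2}. The other requirements of Definition \ref{def:close} follow after decreasing $\alpha$.

Suppose finally that $\|\na u_n\|_{L^\infty}\le\eps_n^{-o(1)}$. Since the limits on the leaves are non-constant, all necks are short, so $J=0$. By Theorem \ref{thm:loj}, any two of our solutions are joined by a smooth path of solutions. The comparison just made shows that the corresponding harmonic maps $\om_t$ depend on $t$ in a locally Lipschitz way in $L^\infty$. Since $\Delta\om_t$ is normal to $N$,
\[
2|E(\om_t)-E(\om_{t'})|=\Big|\int(\om_t-\om_{t'})\cdot(\Delta\om_t+\Delta\om_{t'})\Big|\le C\|\om_t-\om_{t'}\|^2_{L^\infty}.
\]
So the energy is constant along the path.
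\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Maps with $\de_v=0$ are minimisers. Once the claim is known for small $\de_v$, it follows for $\de_v\le1$ by increasing $C$. So it suffices to take $v_n\in\cC\cap H^1$ with $0<\de_n:=\de_{v_n}\to0$ and to find $\alpha>0$ such that, along a subsequence, $v_n$ is $\de_n^\alpha$-close to a generalised minimiser. We call a sequence \emph{negligible} if it is $O(\de_n^c)$ for some $c>0$.

For a map $v$ from any closed surface, let $\cE(v)$ be the infimum of the energy in its homotopy class and let $\de(v)=E(v)-\cE(v)$. Suppose that $D$ is a coordinate disc and that $\phi:D\to N$ agrees with $v$ on $\partial D$. Let $v'$ be the map obtained by replacing $v|_D$ with $\phi$. Let $v'':\hat\C\to N$ be given by $v$ on $D$ and by the reflection of $\phi$ outside $D$. Then
\begin{equation}\label{subadd}
\cE(v)\le\cE(v')+\cE(v''),\qquad\text{and hence}\qquad \de(v')+\de(v'')\le\de(v)+2E(\phi).
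\end{equation}
This is the usual gluing inequality, compare \cite{DK}. Competitors for $v'$ and $v''$ can be made constant on small discs and joined along any prescribed path by a long cylinder, at an arbitrarily small cost in energy.

\textit{Step 1: cutting.}
Let $v_n$ be maps from $\Si$ or $S^2$ with bounded energy and negligible defect, and let $B_n$ be balls of negligible radius. We claim that there are discs $D_n\supset B_n$ of negligible radius and fillings $\phi_n$ of $v_n|_{\partial D_n}$ with negligible energy.

For small $c$, the annulus around $B_n$ with radii $\de_n^c$ and $\de_n^{c/2}$ is disjoint from $B_n$. Fix a small $\eps_1>0$. Dividing the annulus into a fixed number of parts, we find a cylinder $[-\ell,\ell]\times S^1$ with $\ell\ge c'|\log\de_n|$ on which the energy is at most $\eps_1$. Let $e(s)$ be the energy on $[-s,s]\times S^1$.

If $e'(s)\le\eps_1$, the two boundary loops are short. Projecting their harmonic extensions to $N$ gives fillings with energy at most $Ce'(s)$. Cutting along both loops produces three maps. The middle one is a sphere with energy at most $C\eps_1$, so it is null-homotopic. Thus \eqref{subadd} gives $\cE(v_n)\le E(v_n)-e(s)+Ce'(s)$, that is
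\[
e(s)\le\de(v_n)+Ce'(s).
\]
This inequality is trivially true if $e'(s)>\eps_1$. Integrating it yields $e(1)\le\de(v_n)+C\eps_1e^{-\ell/C}$, which is negligible. A suitable circle in $[-1,1]\times S^1$ proves the claim.

\textit{Step 2: the decomposition.}
Fix a small $\eps_2>0$. For a sequence of maps, let $r_n$ be the largest radius, below a fixed bound, such that all balls of radius $r_n$ carry energy at most $\eps_2$. Along a subsequence, either $r_n=\de_n^{o(1)}$ or $r_n$ is negligible. In the second case we apply Step 1 to a ball which carries energy $\eps_2$, and replace the map by the two pieces $v_n'$ and $v_n''$. By \eqref{subadd} both have negligible defect.

Starting from the given sequence, we repeat this on every piece. Before treating a spherical piece we reparametrise it by a M\"obius map so that its energy measure has centre of mass zero, which is possible by Hersch's lemma \cite{Her}. Then small discs carry at most $\frac12+o(1)$ of its energy. Hence all spherical pieces have energy at least $\eps_2/3$, and the process stops after finitely many steps.

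We obtain maps $v_n^0:\Si\to N$ and $v_n^1,\dots,v_n^J:\hat\C\to N$ with negligible defect and with $r_n=\de_n^{o(1)}$. We also obtain a partition of $\Si$ into sets $\Om_{i,n}$ such that $v_n^i=v_n$ on $\Om_{i,n}$ and such that $v^i_n$ has negligible energy elsewhere. The sets $\Om_{i,n}$, $i\geq1$, lie in discs of negligible radius, and the class $\cC$ is recovered by attaching the pieces to each other.

\textit{Step 3: replacing the pieces by harmonic maps.}
Fix $i$ and let $u(t)$ be the harmonic map flow starting at $v_n^i$. By \cite{Str}, if $\eps_2$ is small, $u$ is smooth on $(0,cr_n^2]$, stays in the same homotopy class, and satisfies $|\na u|\le C/r_n$ on $[cr_n^2/2,cr_n^2]$. Since $\int\|\partial_tu\|_{L^2}^2dt\le\de(v_n^i)$, there is a time in the latter interval at which $u_n=u(t)$ satisfies
\[
\|\tau(u_n)\|^2_{L^2}\le Cr_n^{-2}\de(v_n^i),\qquad\|u_n-v_n^i\|_{L^2}^2\le C\de(v_n^i).
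\]
Apply the second part of Proposition \ref{prop:seq}, with $\eps_n$ a small power of $\de_n$. It yields harmonic maps $\om_{i,n}$ which are homotopic to $v_n^i$ and whose energy is independent of $n$. Moreover $\|\na\om_{i,n}\|_{L^\infty}\le\de_n^{-o(1)}$, and $\|v_n^i-\om_{i,n}\|_{L^2}$ is negligible. As in \cite{Top} we now use
\[
\|\na(v_n^i-\om_{i,n})\|^2_{L^2}=2E(v_n^i)-2E(\om_{i,n})+2\int\Delta\om_{i,n}\cdot(v_n^i-\om_{i,n}).
\]
Here $E(v_n^i)-E(\om_{i,n})\le\de(v_n^i)$ and $|\Delta\om_{i,n}|\le C|\na\om_{i,n}|^2\le\de_n^{-o(1)}$. So the left hand side is negligible, and so is $\||\na\om_{i,n}|(v_n^i-\om_{i,n})\|_{L^2}$. Both quantities are conformally invariant, so we may undo the M\"obius maps. By Step 2, $v_n$ is $\de_n^\alpha$-close to the configuration $(\om_{i,n})_i$ for some $\alpha>0$.

The sum $\sum_iE(\om_{i,n})$ converges to $\cE(\cC)$ and is independent of $n$. It therefore equals $\cE(\cC)$, and the configuration is a generalised minimiser. This proves Theorem \ref{thm:main}.

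For Corollary \ref{cor}(i) we may assume that $\de_v$ is small. If $\cE(\cC)$ is not attained, every generalised minimiser contains a non-constant sphere, whose energy is at least $c(N)>0$. So $v$ has energy at least $c(N)/2$ on a set of diameter $C\de_v^\alpha$. This forces $K\de_v^\alpha\ge c$. \qed

\section{Proof of Theorem \ref{thm:loj}}\label{sec:loj}

\subsection{The inductive statement}
We fix a non-principal ultrafilter on $\N$. In this section points and numbers are sequences, statements about them are meant for almost all $n$, and limits are taken along the ultrafilter. An object which does not depend on $n$ is called \emph{standard}. The elements of $\cA$ are standard.

A real point $x=(\xi,L)$ is \emph{asymptotic} if $\xi\to0$ and all $L_j\to\infty$. Let $\fp(x)\subset\cA$ be the prime ideal of functions vanishing at $x$, and let $\K(x)$ be the field of fractions of $\cA/\fp(x)$. Let $r(x)$ be the largest number of elements of $\fp(x)$ with independent differentials at $x$, and put $\dim x=m+k-r(x)$.

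For $H\to\infty$, let $\fm_H$ be the set of numbers bounded by $e^{-cH}$ for some standard $c>0$. It is the maximal ideal in the ring of numbers bounded by $e^{o(H)}$. We use the quantitative implicit function theorem in the following form.

\smallskip
\noindent\textbf{(N)} \emph{Let $g_1,\dots,g_r$ be real analytic, and holomorphic and bounded by $e^{o(H)}$ on a complex ball of radius $e^{-o(H)}$ around $x$. Suppose that $g_i(x)\in\fm_H$ and that some $r\times r$ minor of $dg(x)$ is not in $\fm_H$. Then, in a box of size $e^{-o(H)}$ around $x$, the set $\{g=0\}$ is a graph over the variables not involved in the minor. Its point above $x$ differs from $x$ by elements of $\fm_H$.}
\smallskip

We call a real analytic germ $f$ at $T=+\infty$ \emph{tame} if it extends holomorphically and without zeros to half-strips $\{\re T>T_W,\ |\im T|<W\}$ of every width, and if $|f(T+\zeta)/f(T)|$ is bounded above and below for $|\zeta|<W$ and large real $T$. A field of germs is tame if all its non-zero elements are. If such a field is closed under differentiation, then its elements are eventually monotone, and $f'/f$ has a finite limit for each $f\neq0$.

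\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item[(i)] A non-zero analytic germ which is algebraic over a tame field is tame.
\item[(ii)] Let a tame field of germs in $s$ be closed under differentiation and contain $T$, where $\limsup T(s)/s>0$. Then it remains tame when $T$ is taken as the variable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The coefficients $a_i$ and the discriminant of the minimal polynomial are tame or zero, and the discriminant and $a_0$ are non-zero. So the root extends to half-strips without zeros. At each point its modulus is comparable to one of the finitely many numbers $|a_i/a_j|^{1/(j-i)}$. Each of these varies by a bounded factor on $\{|\zeta|<W\}$. By continuity so does the modulus of the root.

(ii) We show that $T^{-1}$ extends to $\{|\zeta-T(s)|<W\}$ with values at bounded distance from $s$. The derivative $T'$ has a limit in $(0,\infty]$. If the limit is finite, tameness shows that $T'(s+\zeta)$ has the same limit, locally uniformly in $\zeta$, and the claim follows. Otherwise $T'(s+\zeta)/T'(s)$ is within $\frac12$ of $1$ on a disc of fixed radius. Then $T$ maps this disc injectively onto a set containing a disc of radius $cT'(s)\to\infty$.
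\end{proof}

\begin{prop}\label{prop:ind}
Let $x$ be an asymptotic point for $\cA_{m,k}$.
\begin{enumerate}
\item[(a)] Let $H\to\infty$ with $L_j=o(H)$ for all $j$. Then there is $x^*$ with $|x^*-x|\in\fm_H$ at which every $f\in\cA$ with $f(x)\in\fm_H$ vanishes.
\item[(b)] Let $g_1,\dots,g_{r(x)}\in\fp(x)$ have independent differentials at $x$. Then every $f\in\fp(x)$ vanishes on $\{g=0\}$ near $x$.
\item[(c)] If $\dim x=0$, then $k=0$ and $x=0$.
\item[(d)] Let $\dim x=1$, and let $T\in\K(x)$ tend to $+\infty$ at $x$, with $L_j=O(T)$ for all $j$. Then $x$ lies on a standard analytic curve $\gamma$, parametrised by $T$, along which $\xi\to0$ and $L_j\to\infty$. Composition with $\gamma$ identifies $\K(x)$ with a tame field which is closed under differentiation.
\end{enumerate}
\end{prop}

We prove this by induction on $k$, for all $m$. We shall apply it to solutions of systems whose equations are polynomials over $\cA$ in some additional real variables. Given a solution whose $(\xi,L)$ part lies in $\overline{X_\eta}$, with $\eta$ small, we subtract from each bounded coordinate its limit, invert each unbounded additional variable, and clear denominators. By Lemma \ref{lem:adm}(b) this yields an asymptotic point with at most $k$ variables $L_j$. We call this operation \emph{recentring}. It preserves the rank of the system. The equations may also contain $L_j=(L_je^{-L_j})/e^{-L_j}$ polynomially.

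\begin{lemma}\label{lem:comp}
Suppose that Proposition \ref{prop:ind} holds for at most $k$ variables $L_j$. Let $x$ and $g$ be as in (b), and let $\Delta$ be a maximal minor of $dg$ with $\Delta(x)\ne0$. Then for every small $\eta$ the component of $\{g=0,\ \Delta\neq0\}\cap X_\eta$ containing $x$ is standard.
\end{lemma}

\begin{proof}
Put $b_\eta=(\eta^2-|\xi|^2)\prod_j(e^{-1/\eta}-e^{-L_j})$. The set in question is diffeomorphic to the closed submanifold
\[
\{(x,w)\in\overline{X_\eta}\times\R:\ g=0,\ w\Delta b_\eta=1\}
\]
of $\R^{m+k+1}$. Minimise the distance to a standard point $a$ over the component containing $x$. The minimiser and its Lagrange multipliers solve a square system. By Sard's theorem, all solutions of this system are non-degenerate if $a$ is generic. Recentring gives a point of dimension $0$. By (c) the minimiser is standard, and hence so is the component.
\end{proof}

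Theorem \ref{thm:loj} follows from these two results. We apply (a) with $H=|\log\eps_n|$, and then (b) and Lemma \ref{lem:comp} at the point $x^*$. By analyticity, $F$ vanishes on the whole component.

\subsection{Removing the largest variable}
Let $k\ge1$ and assume Proposition \ref{prop:ind} for fewer than $k$ variables $L_j$. Suppose that $T:=L_k$ is the largest one, and put $e_j=\lim L_j/T$ and $I=\{j:e_j>0\}$. We change coordinates as follows. We keep $\xi$ and the $L_j$ with $j\notin I$. We replace $T$ by $\xi_*=1/T$. For $j\in I\setminus\{k\}$ we write $L_j-e_jT$ as $c_j+\xi_j'$ if it converges to a finite number $c_j$, and otherwise as $\pm L_j'$ with $L_j'\to\infty$. This gives $x=\Psi(z^0)$, where $z^0$ is an asymptotic point for a ring $\cA'$ with fewer than $k$ large variables. We call all of these $L_j'$. They are $o(T)$ at $z^0$.

By (a) with $H=T$ there is a point $z^1$ with $|z^1-z^0|\in\fm_T$ and
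\[
\fp:=\fp(z^1)=\{f\in\cA':f(z^0)\in\fm_T\}.
\]
Let $\K=\K(z^1)$ and $p=r(z^1)$, choose $g_1,\dots,g_p$ as in (b), and let $Z=\{g=0\}$.

The restriction of $d\xi_*$ to $Z$ does not vanish at $z^1$. Otherwise (b) would make $\xi_*$ constant on the standard component from Lemma \ref{lem:comp}, although $0\neq\xi_*(z^1)\to0$. So there is a minor $\Delta\notin\fp$ of $dg$ which does not involve the variable $\xi_*$. We call the $p$ variables of this minor \emph{normal}, and the others \emph{tangential}. By (N) and (b) we can move $z^1$ within $Z$, without changing $\fp$, until it has the same tangential coordinates as $z^0$. Then
\begin{equation}\label{xy}
x=\Psi(z^1+e^{-cT}y^0),\qquad y^0\in\R^p,\quad|y^0|\le1,
\end{equation}
for a standard $c\in(0,1)$, where $\R^p$ is identified with the normal directions.

From now on we regard $T=1/\xi_*$ as a function, also at complex points, and write $t=e^{-\re T}$. Let $h\in\cA'\setminus\fp$ be divisible by $\Delta\prod_je^{-L_j'}$. For small $\eta$, let $U(h,\eta)$ be the component containing $z^1$ of the complex manifold
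\[
\{z\in X_\eta^\C:\ g(z)=0,\ T\in S_\eta,\ |h(z)|>t^\eta\}.
\]
On this set $|L_j'|\le C\eta\re T$. Any two of these domains contain a third. Given $\eps>0$, every non-zero element of $\K$ is holomorphic, with modulus between $t^\eps$ and $t^{-\eps}$, on all sufficiently small domains.

\begin{lemma}\label{lem:curve}
The domain $U=U(h,\eta)$ is standard. It contains a standard real curve $\gamma$, parametrised by $T\in(T_0,\infty)$, which extends holomorphically to half-strips of every width, with values in $U(h,\eta/2)$.
\end{lemma}

\begin{proof}
Consider the closed manifold $\{(z,w)\in\overline{X_{\eta/4}}\times\R:\ g=0,\ whb_{\eta/4}=1\}$, on which $d\xi_*\ne0$. Let $P^1$ be its point over $z^1$, so that $|P^1|\le e^{o(T)}$. Fix a generic standard point $a$. Let $Y$ be the component containing $P^1$ of the compact subset
\[
\{P:\ \xi_*(P)=\xi_*(z^1),\ |P-a|\le|P^1-a|\}
\]
of this manifold. On $Y$ we have $|h|\ge e^{-o(T)}$, so $Y$ projects into $U(h,\eta/2)$ and $L_j'=o(T)$ on $Y$.

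A point of $Y$ closest to $a$ is a critical point of the distance on a fibre of $\xi_*$. The corresponding Lagrange system has one more unknown than equations, and by Sard's theorem it has full rank at all its solutions. Recentring gives a point of dimension at most $1$. Its dimension equals $1$ by (c), since $\xi_*\neq0$. So (d) provides a standard curve through this point, parametrised by $T$. Let $\gamma$ be its projection.

The function $h\circ\gamma$ is tame, and its logarithm is $o(T)$ along a sequence. As its logarithmic derivative has a limit, $\log|h\circ\gamma|=o(T)$ on every half-strip. Each bounded coordinate of $\gamma$ differs from its limit by zero or by a tame germ, so it has the same limit on half-strips. For an unbounded $L_j'$, tameness of $e^{-L_j'}$ and the Borel--Carath\'eodory inequality show that $L_j'(T+\zeta)-L_j'(T)$ is bounded. Hence far half-strips are mapped into $U(h,\eta/2)$. Since the component of $z^1$ contains the end of $\gamma$, it is standard.
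\end{proof}

\subsection{A ring with Weierstrass division}
For $0\le l\le p$, let $\cW_l$ consist of the standard holomorphic functions $G(z,y)$, defined for $z$ in some $U=U(h,\eta)$ and $|y_1|,\dots,|y_l|<t^{-\kappa}$ for some $\kappa>0$, which are real at real points and have an expansion
\begin{equation}\label{gevrey}
\Big|G-\sum_{\nu<M}e^{-\nu T}G_\nu\Big|\le t^{\kappa M-C}\qquad\text{for all real }M\in[0,t^{-\kappa}].
\end{equation}
Here $\nu$ runs through a set of reals with $\sum e^{-C\nu}<\infty$. Each $G_\nu$ is a polynomial in $y$ whose coefficients are holomorphic on $U$ and agree near $z^1$ with elements of $\K$. We identify functions which agree after shrinking $U$ and $\kappa$.

\begin{lemma}\label{lem:quasi}
If all $G_\nu$ are zero in $\K[y]$, then $G=0$.
\end{lemma}

\begin{proof}
As $U$ is connected, all $G_\nu$ vanish on $U$. Taking $M=t^{-\kappa}$ in \eqref{gevrey} gives $|G|\le\exp(-e^{\kappa\re T})$ for large $\re T$. Shift the tangential coordinates of $\gamma(T)$, other than $\xi_*$, by $e^{-T}\zeta$, where $\zeta$ is real and $|\zeta|\le1$, and solve $g=0$ for the normal coordinates. Since $|\Delta|\ge ct^{\eta}$, this defines curves $\gamma_\zeta$ which are within $Ct^{1-\eta}$ of $\gamma$ and which map far half-strips into $U$.

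For fixed $\zeta$ and $y$, the function $G(\gamma_\zeta(T),y)$ is holomorphic on a half-strip with $W>\pi/(2\kappa)$ and is bounded there by $\exp(-e^{\kappa\re T})$. By the Phragm\'en--Lindel\"of principle it vanishes. The curves $\gamma_\zeta$ cover an open set of real points of $U$, so $G=0$.
\end{proof}

\begin{lemma}\label{lem:pull}
For $f\in\cA$, the function $f(\Psi(z+e^{-cT}y))$ belongs to $\cW_p$.
\end{lemma}

\begin{proof}
Let $M\le t^{-\kappa}$. Use the function $f^{M'}$ of Definition \ref{def:adm}, with $M_j'$ comparable to a large fixed multiple of $M+1$ for $j\in I$, and with $M'_j=1$ otherwise. This is allowed if $\kappa$ and $U$ are small. Substitute
\[
(\xi,L)=\Psi(z+\theta_0e^{-cT}y),\qquad\mu_j=\theta_je^{-L_j}\quad(j\in I),\qquad\mu_j=e^{-L_j}\quad(j\notin I).
\]
The result is holomorphic and bounded for $|\theta_0|,|\theta_j|<t^{-\kappa_1}$, where $\kappa_1>0$ is fixed and small. At $\theta=(1,\dots,1)$ it is the function in question.

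Give $\theta^a$ the weight $\nu(a)=ca_0+\sum_{j\in I}e_ja_j\le|a|$. By Lemma \ref{lem:adm}(c), the Taylor coefficients with $\nu(a)<M$ are independent of $M$. Each is $e^{-\nu(a)T}$ times a polynomial in $y$, $T$ and the $e^{L_j'}$ with coefficients in $\cA'$, holomorphic on a domain which does not depend on $a$. By Cauchy's estimates, the remaining terms sum to at most $Ct^{\kappa_1M/2}$.
\end{proof}

\begin{lemma}\label{lem:weier}
$\cW_l$ is an integral domain, closed under $\partial/\partial y_i$, and $\cW_0$ is a field. Let $l\geq1$. After a real linear change of $y$, a given non-zero $G\in\cW_l$ is a unit times a monic polynomial in $\cW_{l-1}[y_l]$, and every element of $\cW_l$ is congruent modulo $G$ to such a polynomial of lower degree, not necessarily monic.
\end{lemma}

\begin{proof}
The class is preserved by $\partial/\partial y_i$, by linear changes of $y$ and by multiplication with $e^{\nu T}$, $\nu\in\R$. So it suffices to consider elements with exponents $\nu\ge0$. Fix $z$ and $M$. Let $|\cdot|$ be the $\ell^1$ norm of power series in $y$ with polyradius $(t^{-\kappa/2},\dots,t^{-\kappa/2},t^{-\kappa})$, and put
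\[
\|G\|=\sum_{\nu<M}t^{-\kappa\nu}|e^{-\nu T}G_\nu|+t^{-\kappa M}\Big|G-\sum_{\nu<M}e^{-\nu T}G_\nu\Big|.
\]
This norm is submultiplicative. After decreasing $\kappa$, condition \eqref{gevrey} is equivalent to $\|G\|\le t^{-C}$ for all $z$ and all $M\le t^{-\kappa}$. So $\cW_l$ is a ring, and by Lemma \ref{lem:quasi} it is a domain.

If all exponents of $G$ are positive, then $\|G\|\le\frac14$ once first $\kappa$ and then $U$ are small enough. Indeed, there is $\nu_0$ such that the terms and remainders of order at least $\nu_0$ are small by \eqref{gevrey}, applied with the original $\kappa$. Each of the finitely many other terms contributes at most $t^{\nu/2}$.

Let $G\neq0$. By Lemma \ref{lem:quasi}, after dividing by a power of $e^{-T}$, we have $G=G_0+G_+$ with $0\ne G_0\in\K[y]$ and $\|G_+\|\le\frac14$. This form persists when we multiply by a non-zero element of $\K$ and shrink $\kappa$ and $U$. If $G_0$ is constant in $y$, we normalise it to $1$, and the geometric series inverts $G$. In particular $\cW_0$ is a field.

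In general, a linear change of $y$ and division by an element of $\K$ make $G_0$ monic in $y_l$, of degree $d$ equal to its total degree. By the choice of polyradius, $|G_0-y_l^d|\le\frac12t^{-\kappa d}$ on small $U$. Hence division with remainder by $G_0$, written $f=G_0Qf+Rf$, is given by operators of norm at most $2$ which preserve $\K[y]$. For $f\in\cW_l$ with non-negative exponents, the series
\[
\phi=\sum_{j\ge0}(-G_+Q)^jf
\]
converges, with $\|\phi\|\le2\|f\|$. Each $\phi_\nu$ receives only finitely many contributions, so $\phi\in\cW_l$. By construction $f=G\,Q\phi+R\phi$. For $f=y_l^d$ the leading term of $Q\phi$ is $1$. So $Q\phi$ is a unit, and $G\,Q\phi=y_l^d-R\phi$ is monic.
\end{proof}

For $k=0$ we put $p=m$, $y=\xi$, $y^0=x$ and $\cW_l=\R\{\xi_1,\dots,\xi_l\}$. Lemma \ref{lem:weier} is then the classical Weierstrass theorem. The next lemma holds in both cases.

\begin{lemma}\label{lem:prime}
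$\cW_l$ is Noetherian. Every prime ideal $\fP\subset\cW_l$ contains elements $G_1,\dots,G_r$, with an $r\times r$ minor of $\partial G/\partial y$ outside $\fP$, such that each $F\in\fP$ satisfies $AF\in(G_1,\dots,G_r)$ for some $A\notin\fP$. If $r=l$, then $\cW_l/\fP$ is finite over $\cW_0$.
\end{lemma}

\begin{proof}
We use induction on $l$. For $G\neq0$ the quotient $\cW_l/(G)$ is a finite $\cW_{l-1}$-module, so $\cW_l$ is Noetherian. If $\fP=0$ take $r=0$. Otherwise, by Lemma \ref{lem:weier}, we may assume that $\fP$ contains a monic polynomial in $y_l$ and is generated by polynomials in $\cW_{l-1}[y_l]$. Choose $G_1,\dots,G_{r-1}$ for $\fP'=\fP\cap\cW_{l-1}$. Let $G_r\in\fP$ be a polynomial of least degree whose leading coefficient is not in $\fP'$. Then $\partial G_r/\partial y_l\notin\fP$, which gives the minor. Euclidean division shows that each polynomial in $\fP$, multiplied by a power of this leading coefficient, lies in the ideal generated by $G_r$ and $\fP'$. The remaining assertions follow by induction.
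\end{proof}

\subsection{Proof of Proposition \ref{prop:ind}}
For $k\ge1$, the map $(z,y)\mapsto\Psi(z+e^{-cT}y)$ is a local diffeomorphism from $Z\times\R^p$ which sends $(z^1,y^0)$ to $x$, by \eqref{xy}. Using Lemma \ref{lem:pull} we regard $\cA$ as a subring of $\cW_p$. The elements of $\cW_p$ are then analytic functions near $x$. For $k=0$ we have $\cA=\cW_p$.

(a) At $z=z^1$, each element of $\cW_p$ is bounded by $e^{o(H)}$ on a complex ball of fixed radius around $y^0$. So $\fP=\{G:G(z^1,y^0)\in\fm_H\}$ is a prime ideal. Take $G_1,\dots,G_r$ from Lemma \ref{lem:prime}. By (N) they vanish at a point $(z^1,y^*)$ with $|y^*-y^0|\in\fm_H$. Elements outside $\fP$ do not vanish at this point. So the relations $AF\in(G_1,\dots,G_r)$ show that every $F\in\fP$ vanishes there. The corresponding point $x^*$ has the required properties.

(b) Cramer's rule gives vector fields $V_i$, with coefficients in $\cA$, which annihilate $g$ and span the tangent spaces of $\{g=0\}$ near $x$. Since $r(x)$ is maximal, $V_i\fp(x)\subset\fp(x)$. Choose $F_1,\dots,F_q\in\fp(x)$ which generate the ideal $\fp(x)\cW_p$. Near $x$ they satisfy a linear system $V_iF_j=\sum_lA_{ijl}F_l$ with analytic coefficients. They vanish at $x$, so by uniqueness for ordinary differential equations they vanish on $\{g=0\}$ near $x$. Hence so does all of $\fp(x)$.

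For (c) and (d), let $\fP$ be the ideal of elements of $\cW_p$ vanishing at $x$, and take $G_1,\dots,G_r$ from Lemma \ref{lem:prime}. Note that if $\dim x=1$, then $\K(x)$ is closed under differentiation with respect to any element $T$ which is not constant on $\{g=0\}$, because $d/dT=V_1/V_1(T)$.

Let $k=0$. If $\dim x=0$ then $r=m$, so $\cA/\fP$ is finite over $\R$ and $x=0$. If $\dim x=1$, then $x$ lies on a one-dimensional semianalytic germ, and hence on one of its finitely many half-branches. By Puiseux's theorem this branch is parametrised analytically by $e^{-s}$. Convergent Laurent series in $e^{-s}$ form a tame field, and Lemma \ref{lem:tame}(ii) gives (d).

Let $k\ge1$. Near $x$, the set $\{G_1=\dots=G_r=0\}$ is a manifold of dimension $\dim z^1+p-r$ on which all elements of $\fp(x)$ vanish. Therefore
\[
\dim x\ge\dim z^1+p-r .
\]
As $\xi_*(z^1)\neq0$, the inductive hypothesis gives $\dim z^1\ge1$. This proves (c).

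If $\dim x=1$, then $\dim z^1=1$ and $r=p$, so $\cW_p/\fP$ is finite over $\cW_0$. By induction $z^1$ lies on a curve $\gamma^1$ as in (d), parametrised by $T=1/\xi_*$. As in the proof of Lemma \ref{lem:curve}, it maps far half-strips into each of the domains $U$. Every non-zero element of $\cW_0$ has the form $e^{-\nu T}a(1+G_+)$ with $a\in\K$ and $|G_+|\le\frac14$. So $\cW_0$ restricts to a tame field on $\gamma^1$.

Each $y_i^0$ is a simple real root of an irreducible polynomial over $\cW_0$. It thus lies on one of the finitely many analytic branches $y_i(T)$ of real roots. By Lemma \ref{lem:tame}, $4-y_i(T)^2$ eventually has constant sign, so $y_i(T)$ is bounded. The curve
\[
\gamma(T)=\Psi\big(\gamma^1(T)+e^{-cT}y(T)\big)
\]
passes through $x$, and near $x$ it parametrises $\{G_1=\dots=G_r=0\}$. So $\fP$ vanishes along $\gamma$, and $f\circ\gamma$ is algebraic over $\cW_0$ for every $f\in\cA$. By Lemma \ref{lem:tame}(i) this proves (d) for the parameter $T=L_k$. The other parameters are covered by Lemma \ref{lem:tame}(ii). \qed

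\section{Proof of Proposition \ref{prop:neck}}\label{sec:series}

With $D=z\partial_z$ and $\bar D=\bar z\partial_{\bar z}$, the equation $\cT(u)=0$ reads
\begin{equation}\label{goursat}
D\bar Du=-\Gamma(u)(Du,\bar Du).
\end{equation}
We solve it by a series in $z,w,\bar z,\bar w$ whose coefficients depend on $\sigma=\log|z|^2=-2s$, and in which $e^{-L}$ is replaced by an independent variable $\mu$. Fix a small $\rho$, an integer $M\geq1$ and $L\in S_\rho$ with $e^{\rho\re L}>M$. Put $\varrho=e^{-\re L/2}$. We let $\sigma$ range over the polygonal path with vertices $0$, $-2$, $-16L+2$, $-16L$. For small $\rho$ this path has length at most $1/\varrho$, it satisfies $|d\sigma|\le2|d\re\sigma|$, and $M\varrho\le\frac12$. All constants below are independent of $M$ and $L$.

\textit{Coefficients.}
Let $\mathfrak C$ be the space of series $\phi=\sum_{a\ge0}\mu^a\phi_a(\sigma)$ with $\|\phi\|=\sum\varrho^a\|\phi_a\|<\infty$, where the $\phi_a$ are as follows. For $a<M$, $\phi_a=\sum_{i\le a}c_i\sigma^i$ is a polynomial, with norm $\sum|c_i|\varrho^{-i}$. For $a\ge M$, $\phi_a$ is a continuous function on the path, with the supremum norm. This is a Banach algebra.

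For an integer $m\ne0$ we define a right inverse $I_m$ of $m+\partial_\sigma$ with $\|I_m\|\le2/|m|$. On the polynomial coefficients we use $\sum_i(-\partial_\sigma)^i/m^{i+1}$, noting that $\|\partial_\sigma\|\le M\varrho\le\frac12$ on these. On the other coefficients we use
\[
I_m\phi_a(\sigma)=\int^\sigma e^{m(\sigma'-\sigma)}\phi_a(\sigma')\,d\sigma',
\]
integrating from the end of the path at which $|e^{m\sigma'}|$ is smallest. We also set $I_0\phi=\mu\int_0^\sigma\phi$. Then $\|I_0\|\le1$ and $\partial_\sigma I_0=\mu$.

\textit{Series.}
We impose the relations $zw=\bar z\bar w=\mu^8$. Put $Z_m=z^m$ for $m\ge0$ and $Z_m=w^{-m}$ for $m<0$. Put $Y_m=Z_m$ for $m\ne0$ and $Y_0=\mu$. Define $\bar Z_l$ and $\bar Y_l$ in the same way using $\bar z$ and $\bar w$. Let $\fX$, $\fX'$, $\fX''$ and $\mathfrak Y$ be the spaces of $\ell^1$ sums, with coefficients in $\mathfrak C$, of the monomials
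\[
Z_m\bar Z_l,\qquad Y_m\bar Z_l,\qquad Z_m\bar Y_l,\qquad Y_m\bar Y_l
\]
respectively. Each product $Z_mY_{m'}$ is a non-negative power of $\mu$ times $Y_{m+m'}$. Hence $\fX$ is a Banach algebra, the other spaces are Banach modules over it, and $\fX'\cdot\fX''\subset\mathfrak Y$ with norm at most $1$.

On $\phi Z_m\bar Z_l$, the operators $D$ and $\bar D$ act as $m+\partial_\sigma$ and $l+\partial_\sigma$. Define
\[
\cG(\phi Y_m\bar Y_l)=(I_mI_l\phi)Z_m\bar Z_l,
\]
with the order of $I_m$ and $I_l$ reversed if $l=0$. Then $D\bar D\cG=\mathrm{id}$. The operators $\cG$, $D\cG$ and $\bar D\cG$ are bounded from $\mathfrak Y$ to $\fX$, $\fX'$ and $\fX''$ respectively. Indeed, if $l\neq0$, then $D$ and $\bar D$ send $\cG(\phi Y_m\bar Y_l)$ to
\[
(I_l\phi)Y_m\bar Z_l\qquad\text{and}\qquad(I_l\phi)Y_m\bar Z_l+(l-m)(I_mI_l\phi)Z_m\bar Z_l,
\]
and $|l-m|\,\|I_m\|\,\|I_l\|\le8$. The case $l=0\ne m$ is symmetric. If $m=l=0$, both derivatives equal $\mu I_0\phi$.

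Now consider the solutions
\[
h=h_0+q\mu\sigma+\sum_{m\neq0}(a_mZ_m+b_m\bar Z_m),\qquad\|h\|=|h_0|+|q|+\sum_{m\ne0}|m|(|a_m|+|b_m|),
\]
of $D\bar Dh=0$, with coefficients in $V$. For $u=h+\cG f$, equation \eqref{goursat} becomes the fixed point problem $f=-\Gamma(u)(Du,\bar Du)$ for a $V$-valued $f\in\mathfrak Y$. For $h$ in a ball of fixed radius this is a contraction, and its solution satisfies $\|f\|\le C\|h\|^2$. The solution is holomorphic in $h$. It is also holomorphic in $L$ if we parametrise the middle segment of the path linearly, since this is true of each Picard iterate. Modulo $\mu^M$ the iteration does not involve $L$. So for $a<M$, the coefficient of $\mu^a$ in $u$ is independent of $L$ and is a polynomial of degree at most $a$ in $\sigma$.

\textit{Evaluation.}
For $|\mu|<\varrho$ we evaluate the series on the following circles:
\begin{itemize}
\item $z=e^{-s+i\vartheta}$, $\bar z=e^{-s-i\vartheta}$, $\sigma=-2s$, for $s\in\{0,\log2\}$;
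\item $w=e^{-s-i\vartheta}$, $\bar w=e^{-s+i\vartheta}$, $\sigma=-16L+2s$, for $s\in\{0,\log2\}$;
\item $z=\mu^4e^{i\vartheta}$, $\bar z=\mu^4e^{-i\vartheta}$, $\sigma=-8L$.
\end{itemize}
The remaining variables are determined by $zw=\bar z\bar w=\mu^8$. For $s=0$ the traces of $u$ are bounded in $W^1$, because $\partial_\vartheta=i(D-\bar D)$. For $s=\log2$ they are bounded in $C^2$, because $|Z_m\bar Z_l|\le2^{-|m|-|l|}$ there. On the last circle all $Y_m$ and $\bar Y_l$ are divisible by $\mu$, so $\mu^{-1}\partial_su=-\mu^{-1}(D+\bar D)u$ is bounded.

We thus obtain bounded holomorphic functions $\bd^M(h,L,\mu)$ and $B^M(h,L,\mu)$, given by the formulas for $\bd$ and $B$ with $\mu^{-1}$ in place of $e^L$. They satisfy condition (ii) of Definition \ref{def:adm}. Moreover
\[
\bd^M=\bd^0h+O\big((|\mu|+\|h\|)\|h\|\big),
\]
where $\bd^0$ is a fixed linear isomorphism. Hence we can solve $\bd^M=\bd$ for $h=h(\bd,L,\mu)$, for $\bd$ in a ball of fixed radius. After this substitution, $B^M$ is still bounded and still satisfies (ii).

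For real $L$ and $\mu=e^{-L}$, the series and its first derivatives converge uniformly on the cylinder, and define a solution $U$ with $\bd(U)=\bd$. Since $Du\in\fX'$ and $\bar Du\in\fX''$,
\[
|\na U|\le C\|\bd\|\big(e^{-d(s)}+e^{-L}\big),
\]
so $\|U\|_*\le C\|\bd\|$. By Lemma \ref{lem:stab}, $U$ is independent of $M$, and it is real when $\bd$ is real. By analytic continuation, $B^M(\bd,L,e^{-L})$ is independent of $M$ for complex $L$ as well. This proves (i).

For (ii), take $M=1$ and $h=h(\bd,L,0)$, which does not depend on $L$. Setting $\mu=w=\bar w=0$ in the series gives a solution $U^+$, and setting $\mu=z=\bar z=0$ gives a solution $U^-$. Both are $C^1$ on the closed unit disc and holomorphic in $\bd$. By the Schwarz lemma, replacing $\mu=e^{-L}$ by $0$ changes $h$ and the coefficients of $u$, $Du$ and $\bar Du$ by at most $Ce^{-L}/\varrho=Ce^{-L/2}$. Finally $|w|\le e^{-4L}$ for $s\le4L$, and $|z|\le e^{-4L}$ for $s\ge4L$. This proves (ii). \qed

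\begin{thebibliography}{99}
\bibitem{BMS} A. Bernand-Mantel, C. B. Muratov and T. M. Simon, \emph{A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $S^2$}. Arch. Ration. Mech. Anal. \textbf{239} (2021) 219--299.
\bibitem{CT} J. Chen and G. Tian, \emph{Compactification of moduli space of harmonic mappings}. Comment. Math. Helv. \textbf{74} (1999) 201--237.
\bibitem{DD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}. Ann. of Math. \textbf{128} (1988) 79--138.
\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}. Comm. Anal. Geom. \textbf{3} (1995) 543--554.
\bibitem{DK} F. Duzaar and E. Kuwert, \emph{Minimization of conformally invariant energies in homotopy classes}. Calc. Var. \textbf{6} (1998) 285--313.
\bibitem{GKS} Z. Galal, T. Kaiser and P. Speissegger, \emph{Ilyashenko algebras based on transserial asymptotic expansions}. arXiv:1806.01732.
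\bibitem{Her} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}. C. R. Acad. Sci. Paris \textbf{270} (1970) A1645--A1648.
\bibitem{HZ} J. Hirsch and K. Zemas, \emph{A note on a rigidity estimate for degree $\pm1$ conformal maps on $S^2$}. Bull. Lond. Math. Soc. \textbf{54} (2022) 256--263.
\bibitem{HRT} T. Huxol, M. Rupflin and P. Topping, \emph{Refined asymptotics of the Teichm\"uller harmonic map flow into general targets}. Calc. Var. \textbf{55} (2016).
\bibitem{Il} Yu. S. Ilyashenko, \emph{Finiteness theorems for limit cycles}. Transl. Math. Monogr. \textbf{94}, Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin and P. Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}. J. Reine Angew. Math. \textbf{636} (2009) 1--45.
\bibitem{Kh} A. G. Khovanskii, \emph{Fewnomials}. Transl. Math. Monogr. \textbf{88}, Amer. Math. Soc., 1991.
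\bibitem{LW} F.-H. Lin and C.-Y. Wang, \emph{Energy identity of harmonic map flows from surfaces at finite singular time}. Calc. Var. \textbf{6} (1998) 369--380.
\bibitem{MRS} A. Malchiodi, M. Rupflin and B. Sharp, \emph{\Loj\ inequalities near simple bubble trees}. Amer. J. Math. \textbf{146} (2024) 1361--1397.
\bibitem{Mou} A. Mourtada, \emph{Action de d\'erivations irr\'eductibles sur les alg\`ebres quasi-r\'eguli\`eres d'Hilbert}. Preprint, 2009.
\bibitem{Nash} J. Nash, \emph{Analyticity of the solutions of implicit function problems with analytic data}. Ann. of Math. \textbf{84} (1966) 345--355.
\bibitem{Par} T. H. Parker, \emph{Bubble tree convergence for harmonic maps}. J. Differential Geom. \textbf{44} (1996) 595--633.
\bibitem{QT} J. Qing and G. Tian, \emph{Bubbling of the heat flows for harmonic maps from surfaces}. Comm. Pure Appl. Math. \textbf{50} (1997) 295--310.
\bibitem{Rloj} M. Rupflin, \emph{\Loj\ inequalities for almost harmonic maps near simple bubble trees}. Ann. Inst. H. Poincar\'e C \textbf{42} (2025) 807--850.
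\bibitem{Rlow} M. Rupflin, \emph{Low energy levels of harmonic spheres in analytic manifolds}. J. Funct. Anal. \textbf{289} (2025) 111006.
\bibitem{Rrig} M. Rupflin, \emph{Sharp quantitative rigidity results for maps from $S^2$ to $S^2$ of general degree}. arXiv:2305.17045.
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}. arXiv:2610.13746.
\bibitem{RW} M. Rupflin and S. Woodward, \emph{A sharp quantitative stability result near infinitely concentrated minimisers}. arXiv:2603.25361.
\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}. Ann. of Math. \textbf{113} (1981) 1--24.
\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}. Ann. of Math. \textbf{118} (1983) 525--571.
\bibitem{Str} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}. Comment. Math. Helv. \textbf{60} (1985) 558--581.
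\bibitem{Top2} P. Topping, \emph{Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow}. Ann. of Math. \textbf{159} (2004) 465--534.
\bibitem{Top} P. Topping, \emph{A rigidity estimate for maps from $S^2$ to $S^2$ via the harmonic map flow}. Bull. Lond. Math. Soc. \textbf{55} (2023) 338--343.
\bibitem{Wal} A. Waldron, \emph{\Loj\ inequalities for maps of the 2-sphere}. arXiv:2312.16686.
\bibitem{Wil} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}. J. Amer. Math. Soc. \textbf{9} (1996) 1051--1094.
\bibitem{Yin} H. Yin, \emph{Higher-order neck analysis of harmonic maps and its applications}. Ann. Global Anal. Geom. \textbf{62} (2022).
\end{thebibliography}

\end{document}
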